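\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theoremlet}{Theorem}
\renewcommand{\thetheoremlet}{\Alph{theoremlet}}
\newtheorem{corolet}[theoremlet]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\begin{document}
\title[Buser's inequality on vertex-transitive graphs]{Buser's inequality, mixing and eigenvalue ratios on vertex-transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide which of three consequences of nonnegative curvature persist when curvature is replaced by vertex-transitivity. Buser's inequality fails as badly as it can: we construct finitely generated amenable groups whose $L^2$-isoperimetric profile is comparable, at all scales, to the $L^1$-profile rather than to its square. Hence the F{\o}lner function of a group does not determine the decay of its return probability. We also construct $5$-regular Cayley graphs whose mixing time exceeds the squared diameter by a logarithmic factor, which disproves a conjecture of Lee and Peres. In contrast, the optimal quadratic eigenvalue ratio estimate holds on every finite vertex-transitive graph.
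\end{abstract}

\maketitle

\section{Introduction}

\subsection{Some historical background}

Let $G=(V,E)$ be a finite connected graph of maximal degree $d$. Write $0=\lambda_1<\lambda_2\le\lambda_3\le\cdots$ for the eigenvalues of its non-normalized Laplacian and $h$ for its Cheeger constant. Cheeger's inequality states that
\[
\frac{h^2}{2d}\le\lambda_2\le 2h .
\]
Much more is true if $G$ satisfies the Bakry--\'Emery condition $CD(0,\infty)$, as all abelian Cayley graphs do. With universal constants $C$, one then has
\begin{itemize}
\item Buser's inequality $\lambda_2\le Ch^2$, proved by Klartag, Kozma, Ralli and Tetali \cite{KKRT} in analogy with \cite{Buser};
\item the eigenvalue ratio estimate
\begin{equation}\label{eq:LP}
\lambda_k\le C\,d\,k^2\lambda_2,
\end{equation}
which Liu and Peyerimhoff \cite{LP} deduced from Buser's inequality and the improved Cheeger inequality of \cite{KLLGT};
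\item mixing of the continuous time random walk within time $Cd\diam(G)^2$. This follows from the reverse Poincar\'e inequality in the appendix of \cite{LP}. For Ollivier curvature, see M\"unch and Salez \cite{MS}.
\end{itemize}

The curvature condition has turned out to be very restrictive in bounded degree. Salez \cite{Salez} showed that it excludes expanders, answering the question posed in \cite{LP}. Recently Guo, Huang and Huang \cite{GHH} proved that it forces polynomial growth, after Blachar, Pajot and Salez \cite{BPS} had treated edge-regular graphs. So curvature says nothing about groups of superpolynomial growth.

Abelian Cayley graphs also belong to a second and much richer class, the vertex-transitive graphs. The two classes were compared in \cite{LP}, because in each of them multi-way expanders are ordinary expanders; for vertex-transitive graphs this is a theorem of Mimura \cite{Mimura}. In this article we ask, for each of the three properties above, whether symmetry can replace curvature. For two of them this is a long-standing problem, as we explain next.

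\subsection{Two problems about vertex-transitive graphs}

It is easy to violate Buser's inequality with a \emph{sequence} of finite groups. The lamplighter groups $\Z_2\wr\Z_n^3$ have $h\asymp\lambda_2\asymp n^{-3}$, see \cite{PR}. The real question concerns the large scale geometry of a \emph{single} infinite group.

For a finite nonempty set $\Omega$ in a Cayley graph of degree $d$, let $\phi(\Omega)=|E(\Omega,\Omega^c)|/|\Omega|$, and let $\lambda(\Omega)$ be the lowest Dirichlet eigenvalue of $\Omega$. The $L^1$- and $L^2$-\emph{isoperimetric profiles} are
\[
\Lambda_1(v)=\min_{|\Omega|\le v}\phi(\Omega),\qquad
\Lambda_2(v)=\min_{|\Omega|\le v}\lambda(\Omega).
\]
The first is the inverse of the F{\o}lner function, and the second governs the return probability $p_{2n}(e,e)$ of the simple random walk. Cheeger's inequality now reads
\begin{equation}\label{eq:cheeger}
\frac{\Lambda_1(v)^2}{2d}\le\Lambda_2(v)\le\Lambda_1(v).
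\end{equation}
The first problem is whether every finitely generated group satisfies, with a constant depending on the group, the Buser inequality
\begin{equation}\label{eq:buser}
\Lambda_2(Cv)\le C\,\Lambda_1(v)^2 .
\end{equation}
A weaker form asks whether the F{\o}lner function determines the decay of $p_{2n}(e,e)$. These questions go back to work of Coulhon and of Pittet and Saloff-Coste, see \cite{Cou00,PS99,SZ}. For general manifolds the answer is negative \cite{CL}. For groups, \eqref{eq:buser} holds in all cases known to us in which both profiles have been computed. These include polycyclic groups, lamplighter groups and the flexible examples of Brieussel and Zheng \cite{BZ}. To our knowledge both questions have remained open.

The second problem concerns finite vertex-transitive graphs. Lee and Peres \cite{LeePeres} proved that the random walk satisfies $\Ex\operatorname{dist}(X_0,X_t)^2\ge ct/d$ up to the relaxation time, and they conjectured that this persists up to the mixing time. The conjecture implies
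\begin{equation}\label{eq:mixconj}
\tmix(G)\le C\,d\,\diam(G)^2,
\end{equation}
which is one of the open problems in the book of Levin and Peres \cite[Chapter 26]{LevinPeres}. It was confirmed for nonnegatively curved graphs in \cite{MS}.

\subsection{General setting}

All graphs are unweighted and connected. We put
\[
-\Delta f(x)=\sum_{y\sim x}(f(x)-f(y)),\qquad
\cE(f)=\sum_{\{x,y\}\in E}(f(x)-f(y))^2 .
\]
Thus $\lambda(\Omega)$ is the minimum of $\cE(f)/\|f\|^2$ over nonzero $f$ supported in $\Omega$, where the norm refers to counting measure. The Cayley graph of a group $\Gamma$ with symmetric generating set $S$ has edges $\{\gamma,\gamma s\}$, $s\in S$. The mixing time $\tmix$ is the first time at which the lazy simple random walk is within $1/4$ of the uniform distribution in total variation, for every starting point. We write $\Z_N=\Z/N\Z$. The notation $A\asymp B$ means that $A/B$ stays between two positive constants for all large values of the variable.

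\subsection{Results}

Our main result says that a group can attain the \emph{upper} bound in \eqref{eq:cheeger} at every scale, with a prescribed profile.

\begin{theoremlet}\label{thm:A}
There are universal constants $c,C>0$ with the following property. Let $\omega:[1,\infty)\to[1,\infty)$ be such that $\omega(t)/t^6$ is nondecreasing. Then there is an elementary amenable group, generated by four elements, with a Cayley graph of degree $22$ on which
\[
\frac ct\le\Lambda_2\big(e^{\omega(t)}\big)\le\Lambda_1\big(e^{\omega(t)}\big)\le\frac Ct
\qquad\text{for all }t\ge1 .
\]
\end{theoremlet}

For $\omega(t)=t^a$ with $a\ge6$ we get $\Lambda_2(v)\asymp\Lambda_1(v)\asymp(\log v)^{-1/a}$, so \eqref{eq:buser} fails for all large $v$. This leads to the following answer to the weaker question.

\begin{corolet}\label{cor:B}
Let $a\ge6$ be an integer, and let $\beta\ge 6/7$ satisfy
\begin{equation}\label{eq:range}
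\frac a{a+2}\le\beta\le\frac a{a+1}.
\end{equation}
Then there is a finitely generated amenable group with
\[
\Lambda_1(v)\asymp(\log v)^{-1/a}\qquad\text{and}\qquad-\log p_{2n}(e,e)\asymp n^{\beta}.
\]
In particular, the F{\o}lner function does not determine the decay of the return probability.
\end{corolet}

The restriction \eqref{eq:range} is forced by \eqref{eq:cheeger}. For integers $a\ge12$ the condition $\beta\ge6/7$ is automatic, so Cheeger's inequality is the \emph{only} constraint on the return exponent.

The second problem also has a negative answer.

\begin{theoremlet}\label{thm:C}
There are a constant $c>0$ and finite $5$-regular Cayley graphs $G_N$ with $\diam(G_N)\to\infty$ such that
\[
\tmix(G_N)\ge c\,\diam(G_N)^2\log\diam(G_N).
\]
Hence both \eqref{eq:mixconj} and the conjecture of Lee and Peres are false.
\end{theoremlet}

Since \eqref{eq:LP} was derived from Buser's inequality, one might expect it to fail too. It does not.

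\begin{theoremlet}\label{thm:D}
For every finite vertex-transitive graph of degree $d$ and all $2\le l\le k\le|V|$, we have
\[
\lambda_k\le 2\cdot10^5\,d\,\Big(\frac kl\Big)^2\lambda_l .
\]
\end{theoremlet}

This is optimal in two respects, see Example \ref{ex:opt}.
\begin{itemize}
\item Cycles show that the exponent $2$ cannot be lowered.
\item Products of a complete graph with an edge show that the factor $d$ is needed.
\end{itemize}

\subsection{Organisation of the paper}

Section \ref{sec:blocks} introduces the finite groups from which the examples in Theorem \ref{thm:A} are built, and proves a Poincar\'e inequality for them. Section \ref{sec:profiles} contains the proofs of Theorem \ref{thm:A} and Corollary \ref{cor:B}. Theorems \ref{thm:C} and \ref{thm:D} are proved in Sections \ref{sec:mixing} and \ref{sec:ratio}, which can be read independently. Two standard computations are given in the Appendix.

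\section{The finite building blocks}\label{sec:blocks}

We use a group with $N$ generators which is very large, although any $N-1$ of the generators span a small subgroup. The generators are placed at the $N$ vertices of a three-dimensional torus, and a walker may only apply the generator at its current position. Forbidding one vertex keeps the walker in a small subgroup and creates a relative boundary of order $1/N$. The point is that smoothing cannot lower this cost to $1/N^2$, because a vertex has positive capacity in dimension three.

\subsection{Groups generated by a cycle of elementary matrices}

Throughout Sections \ref{sec:blocks} and \ref{sec:profiles} we fix $p=17$. Let $N\ge3$ and $m\ge1$. Consider matrices over $\F_p[\tau]/(\tau^m)$ whose rows and columns are indexed by $\Z_N$, with matrix units $E_{x,y}$. Put
\[
u_x=I+\tau E_{x,x+1},\qquad K(N,m)=\langle u_x: x\in\Z_N\rangle .
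\]
We have $u_x^p=I$. Shifting all indices defines an action of $\Z_N$ on $K(N,m)$ by automorphisms, which takes $u_x$ to $u_{x+1}$. Groups of this type were used by Ershov and Jaikin-Zapirain \cite{EJ} to prove property (T), and by Kaufman and Oppenheim \cite{KO} to build high dimensional expanders.

\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item The elements $u_x$ and $u_y$ commute unless $y=x\pm1$.
\item Any $N-1$ of the $u_x$ generate a subgroup of order at most $p^{N^2}$.
\item For every $M>1$ there is $m\ge2$ with $M\le|K(N,m)|\le p^{N^2}M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) holds because $E_{x,x+1}E_{y,y+1}=0$ unless $y=x+1$.

For (2), we may assume that $u_{N-1}$ is omitted. Order the indices as $0<1<\dots<N-1$. The upper unitriangular matrices whose $(x,y)$ entry lies in $\F_p\tau^{y-x}$ for all $x<y$ form a group. It has order at most $p^{N(N-1)/2}$ and contains $u_0,\dots,u_{N-2}$.

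For (3), note that $K(N,1)$ is trivial. The reduction map from $K(N,m+1)$ onto $K(N,m)$ has kernel inside $\{I+\tau^mX\}$, where $X$ has entries in $\F_p$. So $|K(N,m+1)|\le p^{N^2}|K(N,m)|$, and it suffices to show that these orders are unbounded. Equivalently, the group generated by the $u_x$ over $\F_p[\tau]$ must be infinite. For distinct $x,y,z$ we have
\[
[I+aE_{x,y},\,I+bE_{y,z}]=I+abE_{x,z}.
\]
Hence, for each pair $x\ne z$, this group contains $I+\tau^iE_{x,z}$ for some $i\ge1$. If this holds for all pairs with some $i\ge s$, then the same identity shows that it holds for all pairs with some $i\ge2s$. So the group is infinite.
\end{proof}

Write $K=K(N,m)$. On the real Hilbert space $\ell^2(K)$ define the orthogonal projections
\[
Q_xf(k)=f(k)-\frac1p\sum_{i=0}^{p-1}f(ku_x^i),\qquad x\in\Z_N,
\]
and put $D=\sum_xQ_x$. The kernel of $D$ consists of the constant functions. Let $\Pi$ be the orthogonal projection onto it. The next lemma is an instance of the angle criterion for property (T), see \cite{DJ,EJ,Kassabov}.

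\begin{lemma}\label{lem:gap}
We have $D^2\ge\frac12D$.
\end{lemma}

\begin{proof}
If $y\ne x\pm1$, then $Q_x$ and $Q_y$ commute, so $Q_xQ_y\ge0$. If $y=x\pm1$, then $Q_xQ_y+Q_yQ_x\ge-p^{-1/2}(Q_x+Q_y)$ by Lemma \ref{lem:heis}. Expanding the square gives $D^2\ge(1-2p^{-1/2})D\ge\frac12D$.
\end{proof}

\subsection{A Poincar\'e inequality}

Now let $N=n^3$ with $n\ge3$ odd, and let $B_n$ be the Cayley graph of $\Z_N$ with generators $\pm2,\pm2n,\pm2n^2$. For a map $\varphi:\Z_N\to\ell^2(K)$, $x\mapsto\varphi_x$, we set
\[
\cE_B(\varphi)=\sum_{\{x,y\}\in E(B_n)}\|\varphi_x-\varphi_y\|^2,\qquad
\cE_K(\varphi)=\sum_{x\in\Z_N}\|Q_x\varphi_x\|^2 .
\]
The following estimate is the key step. Its constant must not depend on $N$ or $m$.

\begin{pro}\label{pro:poincare}
There is a universal constant $C_0$ such that, for all $\varphi$ and all $o\in\Z_N$,
\[
\|\varphi_o-\Pi\varphi_o\|^2\le C_0\big(\cE_B(\varphi)+\cE_K(\varphi)\big).
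\]
\end{pro}

\begin{proof}
Put $w=\varphi_o-\Pi\varphi_o$. Since $w\perp\ker D$, we can write $w=Df$. Let $q_x=Q_xf$, so that $\sum_xq_x=w$. Lemma \ref{lem:gap} gives
\begin{equation}\label{eq:q}
\sum_x\|q_x\|^2=\langle Df,f\rangle\le2\|Df\|^2=2\|w\|^2 .
\end{equation}
As $q_x=Q_xq_x$, we have
\begin{equation}\label{eq:split}
\|w\|^2=\sum_x\langle q_x,\varphi_o\rangle
=\sum_x\langle q_x,Q_x\varphi_x\rangle-\sum_x\langle q_x,\varphi_x-\varphi_o\rangle .
\end{equation}
By \eqref{eq:q}, the first sum on the right is at most $\|w\|\sqrt{2\cE_K(\varphi)}$.

For the second sum, let $g$ be the Green function of $B_n$ with Dirichlet condition at $o$. By Lemma \ref{lem:green} we have $0\le g\le R$ with a universal constant $R$. Define $\psi_y=\sum_xg(x,y)q_x$, and note that $\psi_o=0$. For the bilinear form of $\cE_B$, the reproducing property \eqref{eq:repro} yields
\begin{equation}\label{eq:psi}
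\cE_B(\psi,\varphi)=\sum_x\langle q_x,\varphi_x-\varphi_o\rangle,\qquad
\cE_B(\psi)=\sum_{x,y}g(x,y)\langle q_x,q_y\rangle .
\end{equation}
If $y\ne x\pm1$, then $\langle q_x,q_y\rangle=\langle Q_yQ_xf,f\rangle\ge0$. Therefore
\begin{align*}
\cE_B(\psi)
&\le R\sum_{y\ne x\pm1}\langle q_x,q_y\rangle+R\sum_{y=x\pm1}|\langle q_x,q_y\rangle|\\
&\le R\,\Big\|\sum_xq_x\Big\|^2+2R\sum_{y=x\pm1}|\langle q_x,q_y\rangle|\\
&\le R\|w\|^2+4R\sum_x\|q_x\|^2\le9R\|w\|^2,
\end{align*}
where the sums run over ordered pairs $(x,y)$. By \eqref{eq:psi} and the Cauchy--Schwarz inequality, the second sum in \eqref{eq:split} has modulus at most $\|w\|\sqrt{9R\,\cE_B(\varphi)}$. Thus
\[
\|w\|\le\sqrt{2\cE_K(\varphi)}+\sqrt{9R\,\cE_B(\varphi)},
\]
and the claim holds with $C_0=2+9R$.
\end{proof}

\section{Isoperimetric profiles and return probabilities}\label{sec:profiles}

\subsection{The group}

We combine one block for each scale in a diagonal product. This way of assembling a group is the one used by Brieussel and Zheng \cite{BZ}; the base group and the blocks are different here.

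Let $\omega$ be as in Theorem \ref{thm:A}. Then
\begin{equation}\label{eq:omega}
\omega(t)\ge t^6\quad\text{and}\quad\omega(st)\ge s^6\omega(t)\qquad\text{for }s,t\ge1 .
\end{equation}
For $j\ge1$ put $n_j=3^j$ and $N_j=n_j^3=27^j$. By Lemma \ref{lem:alg} (3) we can choose $K_j=K(N_j,m_j)$ with
\begin{equation}\label{eq:size}
e^{\omega(N_j)}\le|K_j|\le p^{N_j^2}e^{\omega(N_j)} .
\end{equation}
Denote its generators by $u^{(j)}_x$. Define homomorphisms
\[
\pi_j:\Z^3\to\Z_{N_j},\qquad\pi_j(z)=2(z_1+n_jz_2+n_j^2z_3),
\]
and elements
\[
a_z=\big(u^{(j)}_{\pi_j(z)}\big)_{j\ge1}\in\prod_{j\ge1}K_j,\qquad z\in\Z^3 .
\]
Each $a_z$ has order $p$. Let $A$ be the group generated by all the $a_z$. The group $\Z^3$ acts on $K_j$ through $\pi_j$, and in the resulting action on the product, $z$ takes $a_{z'}$ to $a_{z+z'}$. We define
\[
\Gamma_\omega=A\rtimes\Z^3 .
\]
It is generated by $a_0$ and the standard basis $e_1,e_2,e_3$ of $\Z^3$. We use the generating set $S=\{\pm e_1,\pm e_2,\pm e_3\}\cup\{a_0^i:1\le i\le16\}$. In the Cayley graph, the neighbours of $(k,z)$ are
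\begin{equation}\label{eq:nbrs}
(k,z\pm e_i)\quad(1\le i\le3),\qquad(ka_z^i,z)\quad(1\le i\le16).
\end{equation}

\begin{lemma}\label{lem:far}
If $n_j\ge2r$, then the elements $u^{(j)}_{\pi_j(z)}$, $z\in\{0,\dots,r-1\}^3$, commute pairwise.
\end{lemma}

\begin{proof}
The integers $2(z_1+n_jz_2+n_j^2z_3)$ are even, nonnegative, and smaller than $(n_j-1)(1+n_j+n_j^2)=N_j-1$. So no two of them differ by $\pm1$ modulo $N_j$, and Lemma \ref{lem:alg} (1) applies.
\end{proof}

It follows that finitely many of the $a_z$ always generate a finite group. Hence $A$ is locally finite, and $\Gamma_\omega$ is elementary amenable.

\subsection{The two profiles}

We first construct small sets with small boundary.

\begin{pro}\label{pro:upper}
There is a universal constant $C_1\ge1$ such that, for every integer $r\ge4$, some $\Omega\subset\Gamma_\omega$ satisfies
\[
\phi(\Omega)\le\frac{36}r\qquad\text{and}\qquad\log|\Omega|\le C_1\omega(r).
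\]
\end{pro}

\begin{proof}
Let $T_0=\{0,\dots,r-1\}^3$. Split the indices into three classes,
\[
J_1=\{j:N_j\le r\},\quad J_2=\{j:N_j>r,\ n_j<2r\},\quad J_3=\{j:n_j\ge2r\}.
\]
For each $j\in J_2$ choose $x_j\in\Z_{N_j}$ with at most $r^3/N_j$ preimages under $\pi_j$ in $T_0$. Let $T$ be obtained from $T_0$ by deleting all these preimages. The number of deleted points is at most $r^3\sum_{N_j>r}N_j^{-1}\le2r^2$. Thus $|T|\ge r^3/2$, and at most $6r^2+12r^2$ edges of $\Z^3$ leave $T$.

Put $A_T=\langle a_z:z\in T\rangle$ and $\Omega=A_T\times T$. Edges of the second kind in \eqref{eq:nbrs} never leave $\Omega$. Hence
\[
\phi(\Omega)=\frac{|E(T,\Z^3\setminus T)|}{|T|}\le\frac{36}r .
\]

To bound $|A_T|$, we look at its projections.
\begin{itemize}
\item For $j\in J_1$, the image in $K_j$ has order at most $p^{N_j^2}e^{\omega(N_j)}$ by \eqref{eq:size}.
\item For $j\in J_2$, the image in $K_j$ is generated without $u^{(j)}_{x_j}$. It has order at most $p^{N_j^2}$ by Lemma \ref{lem:alg} (2).
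\item The image in $\prod_{j\in J_3}K_j$ is abelian by Lemma \ref{lem:far}. It is generated by at most $r^3$ elements of order $p$, so it has order at most $p^{r^3}$.
\end{itemize}
Consequently,
\[
\log|\Omega|\le\sum_{N_j\le r}\omega(N_j)+\Big(\sum_{n_j<2r}N_j^2+r^3\Big)\log p+3\log r .
\]
By \eqref{eq:omega} the first sum is at most $\omega(r)\sum_{N_j\le r}(N_j/r)^6\le2\omega(r)$. The second sum is at most $2(2r)^6$. Since $r^6\le\omega(r)$, the claim follows.
\end{proof}

Next we show that no set of comparable size has a much smaller eigenvalue.

\begin{pro}\label{pro:lower}
If $\Omega\subset\Gamma_\omega$ and $|\Omega|\le|K_j|/2$, then $\lambda(\Omega)\ge(2C_0N_j)^{-1}$.
\end{pro}

\begin{proof}
Let $f$ be supported in $\Omega$. Consider the map
\[
\Gamma_\omega\to K_j\times\Z_{N_j},\qquad\big((k_i)_i,z\big)\mapsto\big(k_j,\pi_j(z)\big),
\]
and let $\varphi_x(k)$ be the $\ell^2$-norm of $f$ on the fibre over $(k,x)$. Then $\sum_x\|\varphi_x\|^2=\|f\|^2$.

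By \eqref{eq:nbrs}, right multiplication by $\pm e_i$ maps the fibre over $(k,x)$ bijectively onto the fibre over $(k,x\pm2n_j^{i-1})$. Likewise, $a_0^i$ maps it onto the fibre over $(ku_x^i,x)$, where $u_x=u_x^{(j)}$. The triangle inequality in $\ell^2$ therefore gives
\begin{align*}
\cE(f)&\ge\cE_B(\varphi)+\frac12\sum_x\sum_{i=1}^{p-1}\sum_{k\in K_j}\big(\varphi_x(ku_x^i)-\varphi_x(k)\big)^2\\
&=\cE_B(\varphi)+p\,\cE_K(\varphi).
\end{align*}
Each $\varphi_o$ is supported on at most half of $K_j$, so $\|\Pi\varphi_o\|^2\le\frac12\|\varphi_o\|^2$. Proposition \ref{pro:poincare} now yields $\|\varphi_o\|^2\le2C_0\cE(f)$. Summing over $o\in\Z_{N_j}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $t\ge1$, and let $j\ge1$ be minimal with $N_j\ge2t$. Then $N_j\le54t$. By \eqref{eq:omega} and \eqref{eq:size} we have $|K_j|\ge e^{64\omega(t)}\ge2e^{\omega(t)}$. Proposition \ref{pro:lower} gives
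\[
\Lambda_2\big(e^{\omega(t)}\big)\ge\frac1{108\,C_0\,t}.
\]
For the upper bound put $r=\lfloor t/C_1\rfloor$. If $r\ge4$, then $C_1\omega(r)\le\omega(t)$ by \eqref{eq:omega}, and Proposition \ref{pro:upper} gives $\Lambda_1(e^{\omega(t)})\le36/r\le72C_1/t$. If $r<4$, a single vertex gives $\Lambda_1(e^{\omega(t)})\le22\le88C_1/t$. The middle inequality is part of \eqref{eq:cheeger}.
\end{proof}

\subsection{Return probabilities}

We use two known results.

\begin{thm}[Coulhon \cite{Cou96}, Coulhon and Grigor'yan \cite{CG}]\label{thm:coulhon}
Let $b>0$, and consider a Cayley graph of a finitely generated group. If $\Lambda_2(v)\ge c(\log v)^{-1/b}$ for large $v$, then $-\log p_{2n}(e,e)\ge c'n^{b/(b+1)}$ for large $n$, with some $c'>0$. The same implication holds with both inequalities reversed.
\end{thm}

\begin{thm}[Erschler \cite{Erschler}, Pittet and Saloff-Coste \cite{PS02}]\label{thm:lamp}
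The lamplighter group $W_a=\Z_2\wr\Z^a$ satisfies $\Lambda_1(v)\asymp(\log v)^{-1/a}$ and $\Lambda_2(v)\asymp(\log v)^{-2/a}$.
\end{thm}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Put $b=\beta/(1-\beta)$. The assumptions say that $b\ge6$ and $a/2\le b\le a$. Let $\Gamma$ be the group of Theorem \ref{thm:A} for $\omega(t)=t^b$, so that both of its profiles are of order $(\log v)^{-1/b}$. Consider $\Gamma\times W_a$, whose Cayley graph is the Cartesian product of the two Cayley graphs. For $i=1,2$ we have
\[
\max\big\{\Lambda_i^{\Gamma}(v),\Lambda_i^{W_a}(v)\big\}\le\Lambda_i^{\Gamma\times W_a}(v)\le\Lambda_i^{\Gamma}(\sqrt v)+\Lambda_i^{W_a}(\sqrt v).
\]
The first inequality follows by restricting sets and functions to the slices parallel to one factor. The second follows by taking product sets. By Theorem \ref{thm:lamp}, the product thus has $\Lambda_1(v)\asymp(\log v)^{-1/a}$ and $\Lambda_2(v)\asymp(\log v)^{-1/b}$. Theorem \ref{thm:coulhon} gives $-\log p_{2n}(e,e)\asymp n^\beta$.
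\end{proof}

\begin{example}
For $\omega(t)=t^6$, the groups $\Gamma_\omega$ and $\Z_2\wr\Z^6$ both have F{\o}lner function of type $\exp(r^6)$. Their return probabilities are of type $\exp(-n^{6/7})$ and $\exp(-n^{3/4})$, respectively.
\end{example}

\section{Mixing time and diameter}\label{sec:mixing}

On $\Z_L^N$ with generating set $\{\pm1\}^N$, the diameter is of order $L$, while the mixing time is of order $L^2\log N$. This does not contradict \eqref{eq:mixconj}, since the degree is $2^N$. We reduce the degree by a semidirect product, in the spirit of Alon, Lubotzky and Wigderson \cite{ALW}. The diameter survives because a point can be reached with only $N$ changes of direction.

\subsection{The graphs}

Let $N\ge3$ and $L=2N^2+1$. Let $H=\{\pm1\}^{\Z_N}\rtimes\Z_N$ act on $\Z_L^N$ by $((\sigma,x)\cdot y)_i=\sigma_iy_{i-x}$. We define $G_N$ as the Cayley graph of $\Z_L^N\rtimes H$ with five generators: the vectors $\pm(1,\dots,1)$, the sign change at position $0$, and $\pm1\in\Z_N$. The neighbours of $(y,\sigma,x)$ are
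\[
(y\pm\sigma,\sigma,x),\qquad(y,\sigma^x,x),\qquad(y,\sigma,x\pm1),
\]
where $\sigma^x$ is $\sigma$ with its $x$-th sign reversed. The last three moves define a Cayley graph of $H$, of diameter at most $3N$.

\begin{lemma}\label{lem:diam}
We have $(L-1)/2\le\diam(G_N)\le2L$.
\end{lemma}

\begin{proof}
Each move changes $y_0$ by at most one, which gives the lower bound. For the upper bound, start at the identity and let $y\in\Z_L^N$. Since $L$ is odd, each $y_i$ is represented by an odd integer $\tilde y_i\in[-L,L]$. Perform the move $y\mapsto y+\sigma$ exactly $L$ times, and reverse $\sigma_i$ once, after $(L+\tilde y_i)/2$ of these moves. This leads to $y$. Each of the $N$ reversals costs at most $N$ steps. Another $3N$ steps adjust the component in $H$. The total is at most $L+N^2+3N\le2L$.
\end{proof}

\subsection{The lower bound on the mixing time}

\begin{proof}[Proof of Theorem \ref{thm:C}]
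The lazy walk has transition operator $I+\Delta/10$. We start it with $y=0$ and $(\sigma,x)$ uniform in $H$, and write $Y_t\in\Z_L^N$ for its first component. By convexity, it suffices to show that the law of this walk is far from uniform. Put
\[
\theta=\frac{2\pi}L,\qquad\kappa=2-2\cos\theta,\qquad\mu=1-\frac\kappa{10},\qquad t=\Big\lfloor\frac{\log N}\kappa\Big\rfloor .
\]
Then $\kappa\le4\pi^2/L^2$ and $\mu^t\ge e^{-\kappa t/5}\ge N^{-1/5}$.

In this proof, norms and inner products on $H$ refer to the uniform probability measure. For $\xi\in\Z^N$, the transition operator maps $e^{i\theta\langle\xi,y\rangle}f(\sigma,x)$ to $e^{i\theta\langle\xi,y\rangle}M_\xi f(\sigma,x)$, where
\[
M_\xi=I-\tfrac1{10}(-\Delta_H+U_\xi),\qquad U_\xi(\sigma,x)=2-2\cos(\theta\langle\xi,\sigma\rangle).
\]
The operator $M_\xi$ is symmetric, and it is positive semidefinite because $-\Delta_H\le6$ and $U_\xi\le4$. We have
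\begin{equation}\label{eq:char}
\Ex\cos(\theta\langle\xi,Y_t\rangle)=\langle1,M_\xi^t1\rangle .
\end{equation}
For $\xi=e_i$ we have $U_\xi=\kappa$, so \eqref{eq:char} equals $\mu^t$.

Now let $\xi=e_i\pm e_j$ with $i\ne j$. Then $U_\xi=b(1+\eta)$, where $b=2\sin^2\theta=2\kappa-\kappa^2/2$ and $\eta=\pm\sigma_i\sigma_j$. The function $\eta$ has mean zero and modulus one. The spectral gap of a Cayley graph is at least the inverse square of its diameter (see \cite[Chapter 13]{LevinPeres}), so that of $-\Delta_H$ is at least $1/(9N^2)$. If $\|f\|=1$ and $s\le1$ is the norm of $f$ minus its mean, then $|\langle f,\eta f\rangle|\le2s+s^2\le3s$. Hence
\[
\langle f,(-\Delta_H+U_\xi)f\rangle\ge\frac{s^2}{9N^2}+b-3bs\ge b-\frac{81}4N^2b^2\ge2\kappa-82N^2\kappa^2 .
\]
It follows that $\|M_\xi\|\le\mu^2+9N^2\kappa^2\le\mu^2(1+18N^2\kappa^2)$. Since $tN^2\kappa^2\le N^2\kappa\log N\to0$, the quantity \eqref{eq:char} is at most $(1+o(1))\mu^{2t}$ as $N\to\infty$, uniformly in $i$ and $j$.

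Let $\Phi(y)=\sum_i\cos(\theta y_i)$. Using $2\cos\alpha\cos\alpha'=\cos(\alpha+\alpha')+\cos(\alpha-\alpha')$, we obtain
\[
\Ex\,\Phi(Y_t)=N\mu^t\ge N^{4/5},\qquad\Ex\,\Phi(Y_t)^2\le N+(1+o(1))N^2\mu^{2t}.
\]
By Chebyshev's inequality, $\Phi(Y_t)\ge\frac12N^{4/5}$ with probability $1-o(1)$. Under the uniform distribution, $\Phi$ has mean $0$ and variance $N/2$, so the same event has probability $o(1)$. Therefore, for large $N$,
\[
\tmix(G_N)>t\ge\frac{L^2\log N}{4\pi^2}-1 .
\]
Together with Lemma \ref{lem:diam} and $L=2N^2+1$, this proves the theorem.
\end{proof}

\section{Eigenvalue ratios}\label{sec:ratio}

\subsection{Proof of the estimate}

Eigenvalue ratios of homogeneous manifolds were studied by Li \cite{Li}. Our argument uses balls in the spectral embedding, as do Lyons and Oveis Gharan \cite{LO}. We combine a packing estimate for these balls with entrywise powers of the spectral projection.

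Let $G$ be vertex-transitive with $n$ vertices, and let $\lambda=\lambda_l>0$. Let $P$ be the spectral projection of $-\Delta$ onto the eigenvalues in $[0,\lambda]$, and let $m\ge l\ge2$ be its rank. As $P$ commutes with all automorphisms, $P(x,x)=m/n$. Put
\[
\rho(x,y)=\frac nmP(x,y),\qquad\delta(x,y)=\sqrt{2-2\rho(x,y)} .
\]
Then $\rho$ is the Gram matrix of a family of unit vectors, and $\delta$ is an invariant pseudometric. From $P^2=P$, $P1=1$ and $\tr(-\Delta P)\le m\lambda$ we get, for every $x$,
\begin{equation}\label{eq:rho}
\sum_y\rho(x,y)^2=\sum_y\rho(x,y)=\frac nm,\qquad\sum_{y\sim x}(1-\rho(x,y))\le\lambda .
\end{equation}
In particular, every edge has $\delta$-length at most $\varepsilon=\sqrt{2\lambda}$. Fix a vertex $o$, and let $B(x,r)$ denote closed $\delta$-balls.

\begin{lemma}\label{lem:pack}
For all $r\ge0$ we have $\sum_{y\in B(o,r)}\rho(o,y)^2\le24(r+\varepsilon)\,n/m$.
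\end{lemma}

\begin{proof}
Put $s=r+\varepsilon$. If $s>1/4$, the claim follows from \eqref{eq:rho}. So let $s\le1/4$. The average of $\rho(o,\cdot)$ is $1/m\le1/2$, so some vertex has $\delta$-distance at least $1$ from $o$. Follow a path from $o$ to this vertex. For each integer $i\ge0$ with $3si+2s\le1$, let $y_i$ be the first vertex on it with $\delta(o,y_i)\ge3si$. Then $\delta(o,y_i)<3si+s$. Hence the balls $B(y_i,s)$ are pairwise disjoint and lie in $B(o,1)$. There are at least $1/(6s)$ of them, and all have the cardinality of $B(o,s)$. On $B(o,1)$ we have $\rho(o,\cdot)\ge1/2$, so $|B(o,1)|\le4n/m$ by \eqref{eq:rho}. Thus $|B(o,s)|\le24sn/m$, and the claim follows from $\rho^2\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $j=\lceil(220k/l)^2\rceil$. It suffices to show that $\lambda_k\le4dj\lambda$. If $2\lambda j>1$, this follows from $\lambda_k\le2d$. So assume $\varepsilon\le j^{-1/2}$, and consider the matrix
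\[
M(x,y)=\rho(x,y)\Big(\frac{1+\rho(x,y)}2\Big)^j .
\]
It is positive semidefinite by the Schur product theorem, and $\tr M=n$. Since $1-M(x,y)\le(1+j/2)(1-\rho(x,y))$, we get from \eqref{eq:rho} that
\[
\tr(-\Delta M)=\sum_x\sum_{y\sim x}(1-M(x,y))\le\tfrac12(j+2)\lambda n .
\]
Let $P'$ be the spectral projection onto the eigenvalues in $[0,(j+2)\lambda]$, and let $m'$ be its rank. The last inequality gives $\tr((I-P')M)\le n/2$. Hence
\begin{equation}\label{eq:HS}
\frac n2\le\tr(P'M)\le\sqrt{m'}\,\|M\|_{\mathrm{HS}} .
\end{equation}
On the other hand, $(1+\rho)/2=1-\delta^2/4\le e^{-\delta^2/4}$. By Lemma \ref{lem:pack},
\begin{align*}
\|M\|_{\mathrm{HS}}^2&\le n\sum_y\rho(o,y)^2e^{-j\delta(o,y)^2/2}
\le\frac{24n^2}m\int_0^\infty(r+\varepsilon)\,jr\,e^{-jr^2/2}\,dr\\
&=\frac{24n^2}m\Big(\sqrt{\frac\pi{2j}}+\varepsilon\Big)\le\frac{55\,n^2}{m\sqrt j}.
\end{align*}
With \eqref{eq:HS} we obtain $m'\ge m\sqrt j/220\ge k$. Thus $\lambda_k\le(j+2)\lambda\le4dj\lambda$.
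\end{proof}

\begin{example}\label{ex:opt}
On the cycle of length $n$, the ratio $\lambda_k/\lambda_l$ tends to $(\lfloor k/2\rfloor/\lfloor l/2\rfloor)^2$ as $n\to\infty$. The Cartesian product of the complete graph on $d\ge2$ vertices with an edge is vertex-transitive of degree $d$, and it has $\lambda_2=2$ and $\lambda_3=d$. These graphs also serve as examples in \cite{LP}.
\end{example}

\subsection{Open questions}

Our examples leave two ranges undecided. The proof of Theorem \ref{thm:A} needs a F{\o}lner function of size at least $\exp(r^6)$, and the groups it produces are built from blocks of unbounded derived length.

\begin{quest}
Does \eqref{eq:buser} hold for all groups with $\Lambda_1(v)\asymp1/\log v$? Does it hold for all solvable groups?
\end{quest}

For vertex-transitive graphs of bounded degree, the mixing time is at most of order $\diam(G)^2\log|V|$, and hence at most of order $\diam(G)^3$. Theorem \ref{thm:C} gains only a logarithm over $\diam(G)^2$.

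\begin{quest}
Is $\tmix(G)\le\diam(G)^{2+o(1)}$ for vertex-transitive graphs of bounded degree?
\end{quest}

\section*{Appendix}

\renewcommand\thesection{\Roman{section}}
\setcounter{section}{1}
\setcounter{subsection}{0}
\setcounter{thm}{0}

\subsection{Two neighbouring generators}

\begin{lemma}\label{lem:heis}
For $y=x+1$ we have $Q_xQ_y+Q_yQ_x\ge-p^{-1/2}(Q_x+Q_y)$.
\end{lemma}

\begin{proof}
The commutator $[u_x,u_y]=I+\tau^2E_{x,x+2}$ commutes with $u_x$ and $u_y$. So $\langle u_x,u_y\rangle$ is a quotient of the Heisenberg group of order $p^3$, and it suffices to check the inequality in each irreducible unitary representation of that group. In dimension one, the left side is nonnegative.

The other irreducible representations act on $\ell^2(\F_p)$, with $u_x$ a translation and $u_y$ multiplication by a nontrivial character. There $I-Q_x$ and $I-Q_y$ project onto the constants and onto the delta function at $0$. The corresponding unit vectors have inner product $p^{-1/2}$. Hence $T=Q_x+Q_y$ has eigenvalues $1\pm p^{-1/2}$ and $2$, so that $T^2\ge(1-p^{-1/2})T$. The claim follows from $T^2=T+Q_xQ_y+Q_yQ_x$.
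\end{proof}

\subsection{The Green function of the base graph}

Let $o$ be a vertex of $B_n$. Let $g$ be the inverse of the Dirichlet Laplacian on $\Z_N\setminus\{o\}$, extended by zero. It is symmetric, and for all $f:\Z_N\to\mathbb R$ and all $x$,
\begin{equation}\label{eq:repro}
\cE(g(x,\cdot),f)=f(x)-f(o).
\end{equation}

\begin{lemma}\label{lem:green}
There is a universal constant $R$ with $0\le g\le R$.
\end{lemma}

\begin{proof}
As $N$ is odd, $B_n$ is isomorphic to the Cayley graph of $\Z_N$ with generators $\pm1,\pm n,\pm n^2$. For $t\in\Z_N$, let $\xi_t\in[-\frac12,\frac12)^3$ represent $(t,nt,n^2t)/N$ modulo $\Z^3$. The Laplace eigenvalue $\nu_t$ of the $t$-th character is at least $16|\xi_t|^2$.

Suppose that all coordinates of $\xi_t$ have modulus less than $1/(2n)$. Then the second coordinate equals $n$ times the first, and the third equals $n$ times the second. So the first has modulus less than $1/(2N)$, which forces $t=0$. Applying this to differences, we see that the points $\xi_t$ are $1/(2n)$-separated in the maximum norm. Comparison with $n^3\int_{[-1,1]^3}|\xi|^{-2}\,d\xi<\infty$ gives
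\[
\frac4N\sum_{t\ne0}\frac1{\nu_t}\le R
\]
with a universal constant $R$. By Fourier expansion and the Cauchy--Schwarz inequality, it follows that $|f(x)-f(o)|^2\le R\,\cE(f)$ for all $f$ and $x$. For $f=g(x,\cdot)$ we have $\cE(f)=f(x)-f(o)=g(x,x)$ by \eqref{eq:repro}. Hence $g(x,x)\le R$. The maximum principle gives $0\le g(x,y)\le g(x,x)$.
\end{proof}

\end{document}
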